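\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\metric}[2]{\langle #1, #2\rangle}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Area}{Area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\title{Harmonic tori of small energy and the first Dirac eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the infimum of the first positive Dirac eigenvalue over the metrics of unit area in each conformal class on the 2-torus with its trivial spin structure. It is the smaller of the values of the flat metric and of the round sphere, as conjectured by Karpukhin, M\'etras and Polterovich. The proof uses a transform of spinors to classify the harmonic maps of energy at most $8\pi$ that come from this spin structure. As a consequence the infimum is not attained on an open set of conformal classes.
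\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Consider the torus $T_{a,b}=\C/(\Z+\Z(a+ib))$, where $0\le a\le\frac12$, $b>0$ and $a^2+b^2\geq1$. Every conformal torus is equivalent to one of these. Give it the trivial spin structure, that is, the one for which the flat metric has parallel spinors. Let $\lambda_1(g)$ be the smallest positive eigenvalue of the Dirac operator of a metric~$g$, and put
\[
 \Lambda(a,b)=\inf_g\ \lambda_1(g)\Area(g)^{1/2},
\]
where $g$ runs over the smooth metrics conformal to $|dz|^2$. This number is the spinorial counterpart of the Yamabe constant and is often called the B\"ar--Hijazi--Lott invariant. On the 2-sphere the corresponding infimum is $2\sqrt\pi$ (\cite{bar}). In this article we prove that
\begin{equation}
\label{eq:main}
 \Lambda(a,b)=\min\Bigl\{2\sqrt\pi,\ \frac{2\pi}{\sqrt b}\Bigr\}
\end{equation}
for all $a$ and $b$. For $b\geq\pi$ the flat metrics are the only minimizers, and for $b<\pi$ there is no minimizer. This is Theorem~\ref{thm:main}.

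It is known that $\Lambda\le2\sqrt\pi$ on every closed spin surface (\cite{aghm}). Ammann~\cite{ammann} showed that strict inequality yields a solution of a nonlinear Dirac equation, and hence a periodic surface of constant mean curvature. For the non-trivial spin structures on the torus, Ammann and Humbert~\cite{ah} found the limits of the invariant at the ends of the moduli space. The closest earlier result is due to Karpukhin, M\'etras and Polterovich. They related minimizers to harmonic maps, proved~\eqref{eq:main} for $b>2\pi$, and conjectured the formula for the remaining conformal classes (see \cite[Theorem~1.7]{kmp} and the discussion after it). Their range corresponds to harmonic maps into $S^2$ of energy less than $4\pi$. For the conjecture one has to reach the energy $8\pi$. At that level an argument that ignores the spin structure cannot work, because the Gauss maps of the unduloids have smaller energy.

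Our method has a parallel in the work~\cite{dvv} of Dioos, Van der Veken and Vrancken. They write a non-conformal harmonic map into $S^3$ in a coordinate adapted to its Hopf differential and apply a first order transform, which generalizes Lawson's polar construction~\cite{lawson} and can be iterated. We take similar steps for spinors and keep track of the energy that is lost at each step. The spinor transform is not itself new: it underlies the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall~\cite{flpp}. The idea of applying that formula to the spinors at the branch points of the spectral curve also comes from~\cite{flpp}. Spectral curves of Dirac operators with small potential are studied in the preprint~\cite{schmidt} as well, but we do not use it.

In Section~\ref{sec:spinors} we attach a moving frame to a solution of the Dirac equation and recall the link with harmonic maps. In Section~\ref{sec:transform} we define the transform and derive three lower bounds for the $L^2$-norm of a potential. The first two are strict forms of estimates in~\cite{flpp}. The third, Proposition~\ref{prop:even}, is the step that distinguishes the trivial spin structure from the other three.

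In Section~\ref{sec:small} we study the solutions of the nonlinear Dirac equation whose harmonic map has energy at most $8\pi$. We show that they have spectral genus at most two and are therefore centrally symmetric. For the trivial spin structure this forces them to have constant length (Theorem~\ref{thm:rigid}). In Section~\ref{sec:eigenvalue} we deduce~\eqref{eq:main} and a sharp Sobolev inequality.

\section{Spinors and harmonic maps to $S^2$}
\label{sec:spinors}

Let $\Gamma$ be a lattice in $\C$ and $T=\C/\Gamma$. We write $\d$ and $\db$ for the derivatives with respect to $z=x+iy$ and $\bar z$, so that $\Delta=4\d\db$. Integrals are taken with respect to $dx\,dy$. A spinor is a function $\phi=(\phi_1,\phi_2)$ with values in $\C^2$, regarded as a column. The \emph{Dirac equation with potential $U$} is
\begin{equation}
\label{eq:dirac}
 2\db\phi_1=U\phi_2,\qquad 2\d\phi_2=-\bar U\phi_1 .
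\end{equation}
For real $U$ it reads $D\phi=U\phi$, where $D\phi=(-2\d\phi_2,2\db\phi_1)$ is the flat Dirac operator. In Sections~\ref{sec:spinors} to~\ref{sec:small} all potentials are real analytic, and by ellipticity so are all solutions.

If $\phi$ is a solution, then so is $\phi^*=(-\bar\phi_2,\bar\phi_1)$. The spinors $\phi$ and $\phi^*$ are pointwise orthogonal and have the same length. The lowest Taylor term of a non-zero solution at a point $p$ is annihilated by $D$. Hence
\begin{equation}
\label{eq:order}
 \phi=\bigl(c_1(z-p)^m,\ c_2(\bar z-\bar p)^m\bigr)+O(|z-p|^{m+1}),\qquad (c_1,c_2)\neq0 .
\end{equation}
We call $m$ the order of $\phi$ at $p$. In particular zeros are isolated, and raising the order by one imposes at most two complex linear conditions.

The four spin structures on $T$ correspond to the characters $\e\colon\Gamma\to\{\pm1\}$, and the trivial one corresponds to $\e=1$. A spinor is \emph{$\e$-periodic} if $\phi(z+\gamma)=\e(\gamma)\phi(z)$ for all $\gamma\in\Gamma$. For a potential on $T$ we denote by $S_\e$ the space of $\e$-periodic solutions of~\eqref{eq:dirac}. Dimensions are always complex. If $S_\e\neq0$, then $\dim S_\e\geq2$.

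Now fix a non-zero solution $\chi$ of~\eqref{eq:dirac} and put
\[
 n=|\chi|^2,\qquad q=2(\bar\chi_2\,\d\chi_1-\chi_1\,\d\bar\chi_2),\qquad U^+=-\frac qn .
\]
Away from the zeros of $\chi$, the matrix $F$ with columns $\chi$ and $\chi^*$ is a moving frame. By~\eqref{eq:dirac} we have $\d n=\bar\chi_1\d\chi_1+\chi_2\d\bar\chi_2$. Solving this equation and the definition of $q$ for $\d\chi_1$ and $\d\bar\chi_2$ gives the frame equations $\d F=PF$ and $\db F=QF$, where
\begin{equation}
\label{eq:frame}
 P=\begin{pmatrix}\d\log n&-\frac12U^+\\[2pt]-\frac12\bar U&0\end{pmatrix},\qquad
 Q=\begin{pmatrix}0&\frac12U\\[2pt]\frac12\overline{U^+}&\db\log n\end{pmatrix}.
\end{equation}
The compatibility condition $\db P-\d Q+[P,Q]=0$ amounts to
\begin{align}
 \Delta\log n&=|U^+|^2-|U|^2,\label{eq:gauss}\\
 \db q&=n^2\,\d(U/n).\label{eq:codazzi}
\end{align}

Next consider a non-zero $\e$-periodic solution of the nonlinear equation
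\begin{equation}
\label{eq:nld}
 D\psi=|\psi|^2\psi ,
\end{equation}
and write $W(\psi)=\int_T|\psi|^4$. Solutions of class $C^1$ are real analytic by elliptic regularity. We apply the formulas above with $\chi=\psi$ and $U=n$.

\begin{lemma}
\label{lem:nonconformal}
If $W(\psi)<8\pi$, then $q$ is a non-zero constant and $\psi$ has no zeros.
\end{lemma}
\begin{proof}
By~\eqref{eq:codazzi} the function $q$ is holomorphic on $T$, so it is constant. It vanishes at every zero of $\psi$. Therefore it is enough to exclude $q=0$. Away from the zeros of $\psi$, the map $G=\psi_1/\bar\psi_2$ from $T$ to the Riemann sphere satisfies
\[
 \frac{2|\d G|}{1+|G|^2}=|U^+|,\qquad \frac{2|\db G|}{1+|G|^2}=U .
\]
If $q=0$, then $G$ is antiholomorphic and non-constant, and its spherical area is $W(\psi)$. As this area is finite, $G$ extends to all of $T$. Its degree is at least two in absolute value, so $W(\psi)\geq8\pi$.
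\end{proof}

Replacing $\psi(z)$ by $(c^{1/2}\psi_1(cz),\overline{c^{1/2}}\psi_2(cz))$ and $\Gamma$ by $c^{-1}\Gamma$ preserves~\eqref{eq:nld}, the character and $W$, and multiplies $q$ by $c^2$. In the situation of the lemma we may thus assume that $q=-1$. Following~\cite{dvv} we then call $z$ an \emph{adapted coordinate}. If we write $U=n=e^\omega$, then $U^+=e^{-\omega}$ and~\eqref{eq:gauss} is the sinh-Gordon equation
\begin{equation}
\label{eq:sinh}
 \Delta\omega+2\sinh2\omega=0 .
\end{equation}

\begin{remark}
\label{rem:harmonic}
By the spinor representation of surfaces (\cite{friedrich,ammann}), $\psi$ defines a conformal immersion of $\C$ into $\R^3$ with mean curvature one and metric $|\psi|^4|dz|^2$, on which $\Gamma$ acts by translations. Its area per period is $W(\psi)$. Its Gauss map $f\colon T\to S^2$ has stereographic coordinate $G$. This is a non-conformal harmonic map with $\metric{\d f}{\d f}=q$ and energy $\frac12\int|df|^2=2W(\psi)$.
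\end{remark}

\section{The transform}
\label{sec:transform}

Let $\chi$ be a non-zero solution of~\eqref{eq:dirac}. In this section we first show that $\chi$ transforms the other solutions into solutions for the potential $U^+$. Then we use one or two such steps to estimate $\int_TU^2$ from below.

Away from the zeros of $\chi$, we define the \emph{transform} $\phi^+$ of a solution $\phi$ with respect to $\chi$ by
\begin{equation}
\label{eq:transform}
\begin{split}
 \phi_1^+&=\d\phi_1-\phi_1\,\d\log n+\tfrac12U^+\phi_2,\\
 \phi_2^+&=\db\phi_2-\phi_2\,\db\log n-\tfrac12\overline{U^+}\phi_1 .
\end{split}
\end{equation}

\begin{theorem}
\label{thm:transform}
The spinor $\phi^+$ solves the Dirac equation with potential $U^+$. It vanishes identically if and only if $\phi$ is a linear combination of $\chi$ and $\chi^*$ with constant coefficients.
\end{theorem}
\begin{proof}
Write $\phi=FY$, where $Y$ takes values in $\C^2$. By~\eqref{eq:dirac} and~\eqref{eq:frame},
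\[
 F\d Y=\d\phi-P\phi=(\phi_1^+,0),\qquad F\db Y=\db\phi-Q\phi=(0,\phi_2^+).
\]
This proves the second assertion. Differentiating once more gives
\[
 (\db-Q)(\phi_1^+,0)=F\d\db Y=(\d-P)(0,\phi_2^+).
\]
The two components of this identity are $2\db\phi_1^+=U^+\phi_2^+$ and $2\d\phi_2^+=-\overline{U^+}\phi_1^+$.
\end{proof}

\begin{remark}
The map $Y$ into $\C^2$, which we may identify with the quaternions, is weakly conformal, and $\phi^+$ records its differential. The transforms in~\cite{dvv} are also obtained by differentiating a conformal map. Indeed, if $f$ is a non-conformal harmonic map into the unit quaternions and $z$ is adapted, then $Y=e^{\mp2x}f$ is conformal and their maps are $f^\pm=-fY_x^{-1}Y_y$. For $\chi=\psi$ the step from $e^\omega$ to $e^{-\omega}$ leads to the parallel surface of constant mean curvature. Under the Lawson correspondence this is the polar construction.
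\end{remark}

For the rest of this section $U$ is a \emph{positive} real analytic function on $T$. We need a standard fact from potential theory.

\begin{lemma}
\label{lem:mass}
Let $Z\subset T$ be finite and let $h\geq0$ be a bounded smooth function on $T\setminus Z$ that is not identically zero. Suppose that $\Delta\log h+U^2\geq0$ where $h>0$. Then the distribution $\sigma=\Delta\log h+U^2$ is a non-negative measure on $T$ of total mass $\int_TU^2$. If $h=O(|z-p|^{2m})$ near $p$, then $\sigma(\{p\})\geq4\pi m$.
\end{lemma}
\begin{proof}
On a small disc choose a smooth $\theta$ with $\Delta\theta=U^2$. The function $\log h+\theta$ is subharmonic outside $Z$ and locally bounded above, so it extends subharmonically across $Z$. As $T$ is connected, it is not identically $-\infty$ on any disc. Hence $\log h$ is integrable and $\sigma\geq0$. The total mass is found by testing with the constant function~$1$. For the last assertion apply the same extension argument to $\log h+\theta-2m\log|z-p|$.
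\end{proof}

The first estimate is the spinorial form of the Li--Yau inequality (\cite{liyau,flpp}).

\begin{proposition}
\label{prop:zeros}
If a non-zero $\chi\in S_\e$ has $m\geq1$ zeros on $T$, counted with their orders, then $\int_TU^2>4\pi m$. In particular, if $\int_TU^2\le4\pi$, then $\dim S_\e\le2$ for every $\e$.
\end{proposition}
\begin{proof}
Equation~\eqref{eq:gauss} and Lemma~\ref{lem:mass} with $h=n$ give
\[
 \int_TU^2\geq4\pi m+\int_T|U^+|^2 .
\]
If $U^+$ vanished identically, the real function $U/n$ would be constant by~\eqref{eq:codazzi}. This is impossible, since $U>0$ and $n$ has a zero. Finally, if $\dim S_\e\geq3$, then some non-zero element of $S_\e$ vanishes at a given point.
\end{proof}

For the second estimate we transform twice.

\begin{proposition}
\label{prop:eight}
If $\dim S_1\geq8$, then $\int_TU^2>16\pi$.
\end{proposition}
\begin{proof}
The elements of $S_1$ of order at least two at the origin form a space of dimension at least four. Choose $\chi\neq0$ in this space with the smallest possible order $m\geq2$. By~\eqref{eq:order} the space also contains some $\phi\neq0$ of order $m'>m$. Every non-zero combination of $\chi$ and $\chi^*$ has order $m$, so the transform $\phi^+$ with respect to $\chi$ is not identically zero.

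Put $n^+=|\phi^+|^2$ and let $U^{++}$ be the potential obtained from $U^+$ and $\phi^+$. The function $h=nn^+$ is defined on $T$ minus the zeros of $\chi$. Adding the equations~\eqref{eq:gauss} for $\chi$ and for $\phi^+$ gives
\[
 \Delta\log h+U^2=|U^{++}|^2\qquad\text{where }h>0 .
\]
By~\eqref{eq:transform} we have $h\le C(|\chi||d\phi|+|d\chi||\phi|)^2$. So $h$ is bounded, and $h=O(|z|^{2(m+m'-1)})$ at the origin. Since $m+m'-1\geq2m\geq4$, Lemma~\ref{lem:mass} gives $\int_TU^2\geq16\pi$.

Suppose that equality holds. Then $m=2$ and $\sigma=16\pi\delta_0$. It follows that $h=|z|^8e^\theta$ near the origin with $\theta$ smooth, and that $U^{++}=0$. Equation~\eqref{eq:codazzi} for $\phi^+$ then shows that $U^+/n^+=-q/h$ is antiholomorphic on a punctured disc. Hence
\[
 q=z^4e^\theta\,\bar k
\]
for a holomorphic function $k$ on the punctured disc. By~\eqref{eq:order} the terms of degree three in the definition of $q$ cancel, so $q=O(|z|^4)$. Therefore $k$ is bounded and extends holomorphically to the origin, which implies $\db q=O(|z|^4)$.

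On the other hand $n=c|z|^4+O(|z|^5)$ with $c>0$, and~\eqref{eq:codazzi} for $\chi$ gives
\[
 \db q=n\,\d U-U\,\d n=-2c\,U(0)\,z\bar z^2+O(|z|^4).
\]
This is a contradiction.
\end{proof}

A torus in $\R^3$ that induces the trivial spin structure cannot be embedded (\cite{pinkall}), so its Willmore energy is at least $8\pi$ by~\cite{liyau}. The third estimate is an analogue of this fact in which central symmetry produces the double point.

\begin{proposition}
\label{prop:even}
If $U(-z)=U(z)$ and $\dim S_1\geq4$, then $\int_TU^2>8\pi$.
\end{proposition}
\begin{proof}
Suppose that $\int_TU^2\le8\pi$. By Proposition~\ref{prop:zeros} a non-zero element of $S_1$ has at most one zero, and this zero is simple.

The formula $(\iota\phi)(z)=(-\phi_1(-z),\phi_2(-z))$ defines a complex linear involution of $S_1$. It satisfies $\iota(\phi^*)=-(\iota\phi)^*$, so its two eigenspaces have the same dimension. Hence there is a two-dimensional space $E\subset S_1$ of solutions with $\phi_1$ odd and $\phi_2$ even. Choose a basis $\phi,\phi'$ of $E$ and consider the function
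\[
 \Omega=\phi_1\phi_2'-\phi_2\phi_1'
\]
on $T$. A change of basis multiplies $\Omega$ by a non-zero constant.

Let $p$ be one of the four points of $T$ with $p=-p$. Because the elements of $E$ are periodic, their first components are odd about $p$ and their second components are even about $p$. In particular the first components vanish at $p$, so we can choose the basis with $\phi(p)=0$. By~\eqref{eq:order} and parity, every element of $E$ that vanishes at $p$ has the form
\[
 \bigl(c(z-p),0\bigr)+O(|z-p|^2).
\]
For $\phi$ we have $c\neq0$, since its zero is simple. Moreover $\phi'(p)\neq0$, since otherwise a non-zero combination of $\phi$ and $\phi'$ would have a double zero. Therefore
\[
 \Omega=c\,\phi_2'(p)\,(z-p)+O(|z-p|^2),\qquad c\,\phi_2'(p)\neq0 ,
\]
and $p$ is an isolated zero of $\Omega$ of index $+1$.

If a complex function on a closed oriented surface has finitely many zeros, their indices add up to zero. So $\Omega$ must have a further zero $p'$, and $p'\neq-p'$. Some non-zero element of $E$ vanishes at $p'$. By parity it also vanishes at $-p'$, which is a contradiction.
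\end{proof}

\section{Harmonic tori of small energy}
\label{sec:small}

In this section we address the following question: which solutions of~\eqref{eq:nld} satisfy $W(\psi)\le4\pi$? Throughout, $\psi$ is a non-zero $\e_0$-periodic solution with $W(\psi)\le4\pi$, the coordinate $z$ is adapted, and the spaces $S_\e$ belong to the potential $U=|\psi|^2=e^\omega$. We will see that a non-constant $\omega$ produces solutions of the linear equation for other spin structures. The estimates of Section~\ref{sec:transform} can then be applied on covers of $T$.

For $\mu\in\C^*$ consider the system
\begin{equation}
\label{eq:lax}
 \d\phi=P_\mu\phi,\qquad\db\phi=Q_\mu\phi ,
\end{equation}
where
\[
 P_\mu=\begin{pmatrix}\d\omega&-\frac\mu2e^{-\omega}\\[2pt]-\frac12e^\omega&0\end{pmatrix},\qquad
 Q_\mu=\begin{pmatrix}0&\frac12e^\omega\\[2pt]\frac1{2\mu}e^{-\omega}&\db\omega\end{pmatrix}.
\]
By~\eqref{eq:sinh} it is integrable for every $\mu$. We call its solutions on $\C$ \emph{$\mu$-solutions}. They all solve the same Dirac equation, the one with potential $e^\omega$. If $\phi$ is a $\mu$-solution, then $\phi^*$ is a $1/\bar\mu$-solution. By~\eqref{eq:frame}, $\psi$ is a $1$-solution.

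A \emph{polynomial Killing field} is a $\Gamma$-periodic map $\xi$ into the traceless $2\times2$ matrices whose entries are Laurent polynomials in $\mu$, such that $\d\xi=[P_\mu,\xi]$ and $\db\xi=[Q_\mu,\xi]$. We use the finite type theorem of Pinkall and Sterling. The references state it in gauge equivalent forms.

\begin{theorem}[\cite{ps}, see also \cite{hitchin,bfpp}]
\label{thm:ps}
Every real $\Gamma$-periodic solution of~\eqref{eq:sinh} has a non-zero polynomial Killing field.
\end{theorem}

If we write
\[
 \xi=\begin{pmatrix}u&\mu v\\w&-u\end{pmatrix},
\]
the equations for a Killing field become
\begin{equation}
\label{eq:killing}
\begin{aligned}
 2\d u&=\mu(e^\omega v-e^{-\omega}w),&\qquad 2\db u&=e^\omega w-e^{-\omega}v,\\
 \d v&=v\,\d\omega+e^{-\omega}u,&\db v&=-v\,\db\omega-\mu^{-1}e^\omega u,\\
 \d w&=-w\,\d\omega-e^\omega u,&\db w&=w\,\db\omega+\mu^{-1}e^{-\omega}u .
\end{aligned}
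\end{equation}
Let $\K_j$ be the space of Killing fields for which $v$ and $w$ are polynomials in $\mu$ of degree at most $j$. After multiplication by a power of $\mu$, every polynomial Killing field lies in some $\K_j$. The smallest $d$ with $\K_d\neq0$ is the \emph{spectral genus}. For Killing fields we denote the coefficients of $\mu^j$ by $u_j$, $v_j$ and $w_j$.

\begin{lemma}
\label{lem:normal}
If $d=0$, then $\omega$ is constant. If $d\geq1$, there is a field $\xi\in\K_d$ with the following properties.
\begin{enumerate}
\item[(a)] $\xi(z,\mu)\neq0$ for all $z\in\C$ and $\mu\in\C^*$.
\item[(b)] $u=u_1\mu+\dots+u_d\mu^d$, where $u_1=-2c\,\db\omega$ and $u_d=-2c'\d\omega$ for non-zero constants $c$ and $c'$.
\item[(c)] $\det\xi$ does not depend on $z$. It has $2d$ roots in $\C^*$, counted with multiplicity, and $1$ is not a root.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be any non-zero element of $\K_d$. The two equations for $v$ in~\eqref{eq:killing} show that $u$ is a polynomial of degree at most $d$ without constant term. If $d=0$ we get $u=0$. Then $v=e^{2\omega}w$ and $v=e^{-2\omega}w$, and $v$ has no zeros because $\xi$ solves a linear system. So $\omega=0$. From now on let $d\geq1$.

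If $\xi(z,\alpha)=0$ for one $z$ and some $\alpha\in\C^*$, then this holds for all $z$, and $\xi/(\mu-\alpha)$ lies in $\K_{d-1}$. This proves~(a). Minimality of $d$ also shows that neither $(v_0,w_0)$ nor $(v_d,w_d)$ vanishes identically.

The lowest terms in~\eqref{eq:killing} give $e^\omega w_0=e^{-\omega}v_0$ and $\d(e^{-\omega}v_0)=0$. By periodicity $v_0=ce^\omega$ and $w_0=ce^{-\omega}$ for a constant $c\neq0$. The equation for $\db v$ now gives $u_1=-2c\,\db\omega$. In the same way the highest terms give $v_d=c'e^{-\omega}$, $w_d=c'e^\omega$ and $u_d=-2c'\d\omega$. This proves~(b), and it shows that
\[
 -\det\xi=u^2+\mu vw=\mu\,(c^2+\dots+c'^2\mu^{2d}).
\]
The determinant is independent of $z$ because the derivatives of $\xi$ are commutators with~$\xi$.

It remains to choose $\xi$ such that $1$ is not a root. The conjugate transpose of the traceless part of $P_{1/\bar\mu}$ is minus the traceless part of $Q_\mu$. Hence
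\[
 \xi(z,\mu)\mapsto\mu^{d+1}\,\overline{\xi(z,1/\bar\mu)}^{\,t}
\]
is an antilinear involution of $\K_d$. Choose a non-zero $\xi$ fixed by it. Then $\xi(z,1)$ is a non-zero traceless Hermitian matrix, so its determinant is not zero.
\end{proof}

\begin{lemma}
\label{lem:characters}
There are at least $d$ characters $\e\neq\e_0$ with $S_\e\neq0$.
\end{lemma}
\begin{proof}
Assume $d\geq1$, take $\xi$ as in Lemma~\ref{lem:normal} and put $\xi_0(\mu)=\xi(0,\mu)$. Let $\Psi(z,\mu)$ be the fundamental matrix of~\eqref{eq:lax} with $\Psi(0,\mu)=I$. It is holomorphic in $\mu\in\C^*$. For $\gamma\in\Gamma$ we have $\Psi(z+\gamma,\mu)=\Psi(z,\mu)M_\gamma(\mu)$. Here $\det M_\gamma=1$, since $\det\Psi=e^{\omega-\omega(0)}$. As $\xi=\Psi\xi_0\Psi^{-1}$ is periodic, $M_\gamma$ commutes with $\xi_0$. The matrix $\xi_0$ is traceless and never zero, so
\[
 M_\gamma=r_\gamma I+s_\gamma\xi_0,\qquad r_\gamma^2+s_\gamma^2\det\xi_0=1 ,
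\]
for holomorphic functions $r_\gamma$ and $s_\gamma$ on $\C^*$.

Let $\alpha\in\C^*$ be a root of $\det\xi$ of multiplicity $m$. Then $r_\gamma=\e(\gamma)+O((\mu-\alpha)^m)$ with $\e(\gamma)=\pm1$. Choose a vector $e$ with $\xi_0(\alpha)e\neq0$ and consider the $\mu$-solutions
\[
 \phi^\mu(z)=\Psi(z,\mu)\,\xi_0(\mu)e .
\]
Since $\xi_0^2=-(\det\xi_0)I$, they satisfy
\begin{equation}
\label{eq:almost}
 \phi^\mu(z+\gamma)=\e(\gamma)\phi^\mu(z)+O((\mu-\alpha)^m).
\end{equation}
So $\e$ is a character and $\phi=\phi^\alpha$ is a non-zero element of $S_\e$. By Proposition~\ref{prop:zeros}, $\phi$ and $\phi^*$ form a basis of $S_\e$. Let $L$ be the endomorphism of $S_\e$ with $L\phi=\alpha\phi$ and $L\phi^*=\bar\alpha^{-1}\phi^*$.

The transform with respect to $\psi$ detects the parameter $\mu$. Indeed, by~\eqref{eq:transform} and~\eqref{eq:lax} every $\mu$-solution $\eta$ satisfies
\begin{equation}
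\label{eq:detect}
 \eta_2-2e^\omega\eta_1^+=\mu\,\eta_2 .
\end{equation}
By linearity $\eta_2-2e^\omega\eta_1^+=(L\eta)_2$ for all $\eta\in S_\e$. Moreover a solution of the Dirac equation is determined by its second component, because $U>0$. Therefore every $\mu$-solution $\eta$ in $S_\e$ satisfies $L\eta=\mu\eta$.

This has two consequences. First, $\e\neq\e_0$, since $\psi$ is a $1$-solution and $\alpha\neq1$. Second, at most two distinct roots lead to the same character.

Finally we show that $m=1$. If $m\geq2$, then by~\eqref{eq:almost} the derivative $\dot\phi$ of $\phi^\mu$ at $\mu=\alpha$ is $\e$-periodic. It solves the Dirac equation, which does not involve $\mu$. So $\dot\phi\in S_\e$, and differentiating~\eqref{eq:detect} gives $(L-\alpha)\dot\phi=\phi$. This is impossible, because $L$ is diagonal and $\phi$ is an eigenvector with eigenvalue $\alpha$. Hence there are $2d$ distinct roots, and the lemma follows.
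\end{proof}

\begin{proposition}
\label{prop:symmetric}
The spectral genus is at most two, and $\omega(p-z)=\omega(p+z)$ for every critical point $p$ of $\omega$.
\end{proposition}
\begin{proof}
If $d\geq3$, then all four spaces $S_\e$ are non-zero by Lemma~\ref{lem:characters}. Their direct sum has dimension at least eight and consists of periodic solutions on the fourfold cover $\C/2\Gamma$. Proposition~\ref{prop:eight} on this cover gives $4W(\psi)>16\pi$, contrary to our assumption. So $d\le2$.

For the second assertion we may assume that $p=0$ and that $d$ is $1$ or $2$. Consider the finite collection of functions $\omega,u_j,v_j,w_j$. The equations~\eqref{eq:killing} together with
\[
 \d\omega=-\frac{u_d}{2c'},\qquad\db\omega=-\frac{u_1}{2c}
\]
express all their first derivatives as smooth functions of their values. The reflected collection
\[
 \omega(-z),\quad-u_j(-z),\quad v_j(-z),\quad w_j(-z)
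\]
solves the same system. Since $d\le2$, each $u_j$ is a multiple of $\d\omega$ or $\db\omega$ and thus vanishes at the origin. So the two collections agree at the origin. By uniqueness for ordinary differential equations they agree along every ray.
\end{proof}

Up to this point the spin structure was arbitrary. For the trivial one we can now answer our question.

\begin{theorem}
\label{thm:rigid}
Let $\psi$ be a non-zero $\Gamma$-periodic solution of $D\psi=|\psi|^2\psi$ with $\int_T|\psi|^4\le4\pi$. Then $|\psi|$ is constant.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:nonconformal} we may use an adapted coordinate. Put the origin at a maximum of $\omega$. Then $U=e^\omega$ is even by Proposition~\ref{prop:symmetric}. Suppose that $\omega$ is not constant. By Lemmas~\ref{lem:normal} and~\ref{lem:characters} there is a character $\e\neq1$ with $S_\e\neq0$. The space $S_1\oplus S_\e$ has dimension at least four and consists of periodic solutions on the double cover $\C/\ker\e$. Proposition~\ref{prop:even} on this cover gives $2W(\psi)>8\pi$, which is a contradiction.
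\end{proof}

In the language of Remark~\ref{rem:harmonic} the theorem says the following. If a periodic immersion with mean curvature one induces the trivial spin structure on $T$ and has area at most $4\pi$ per period, then it covers a round cylinder, and its Gauss map winds around a great circle.

\section{The first Dirac eigenvalue}
\label{sec:eigenvalue}

In this section we prove~\eqref{eq:main}. We first recall the facts about Dirac eigenvalues that we need; for details see~\cite{ammann,kmp}.

Fix a spin structure $\e$ on $T$ and let $g=\rho^2|dz|^2$ with $\rho$ smooth and positive. By conformal covariance, the Dirac operator of $g$ sends $\rho^{-1/2}\psi$ to $\rho^{-3/2}D\psi$. So its eigenvalues are the numbers $\lambda$ for which $D\psi=\lambda\rho\psi$ has a non-zero $\e$-periodic solution. Every eigenvalue satisfies $\lambda^2\geq\lambda_1(g)\lambda$. Hence the spectral theorem gives
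\begin{equation}
\label{eq:rayleigh}
 \lambda_1(g)\int_T\metric{D\psi}{\psi}\le\int_T\rho^{-1}|D\psi|^2
\end{equation}
for all smooth $\e$-periodic spinors. Let $\Lambda$ be the infimum of $\lambda_1(g)\Area(g)^{1/2}$ over these metrics. We quote the two-dimensional case of results that hold for every spin structure, whether or not there are harmonic spinors.

\begin{theorem}[\cite{aghm,ammann}]
\label{thm:ammann}
One has $0<\Lambda\le2\sqrt\pi$. If $\Lambda<2\sqrt\pi$, there is an $\e$-periodic spinor $\varphi$ of class $C^1$ with $D\varphi=\Lambda|\varphi|^2\varphi$ and $\int_T|\varphi|^4=1$.
\end{theorem}

To treat the case $\Lambda=2\sqrt\pi$ we also need the Euler--Lagrange equation of a minimizing metric. It is well known, and we include the short argument.

\begin{lemma}
\label{lem:euler}
If $g=\rho^2|dz|^2$ attains $\Lambda$, then~\eqref{eq:nld} has an $\e$-periodic solution with $|\psi|^2=\lambda_1(g)\rho$ and $W(\psi)=\Lambda^2$.
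\end{lemma}
\begin{proof}
Put $U=\lambda_1(g)\rho$, so that $\|U\|_{L^2}=\Lambda$, and let $\psi\neq0$ solve $D\psi=U\psi$. For every smooth positive function $\tilde\rho$, the inequality~\eqref{eq:rayleigh} gives
\[
 \Lambda\int_TU|\psi|^2\le\|\tilde\rho\|_{L^2}\int_T\tilde\rho^{-1}U^2|\psi|^2 .
\]
Equality holds for $\tilde\rho=U$. The first variation of the right hand side at this point must vanish, so $|\psi|^2$ is a constant multiple of $U$. It only remains to rescale $\psi$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $T_{a,b}$ carry the trivial spin structure. Then
\[
 \Lambda(a,b)=\min\Bigl\{2\sqrt\pi,\ \frac{2\pi}{\sqrt b}\Bigr\}.
\]
If $b\geq\pi$, the infimum is attained by the flat metrics and by no other metric. If $b<\pi$, it is not attained.
\end{theorem}
\begin{proof}
The metric $|dz|^2$ has area $b$. Its Dirac eigenvalues are the numbers $\pm2\pi|k|$, where $k$ runs over the dual lattice, and the shortest non-zero $k$ has length $1/b$. So a flat metric has $\lambda_1\Area^{1/2}=2\pi/\sqrt b$. Together with Theorem~\ref{thm:ammann} this shows that $\Lambda$ is at most the stated minimum.

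For the reverse inequality we may assume that $\Lambda<2\sqrt\pi$. Take $\varphi$ as in Theorem~\ref{thm:ammann}. Then $\psi=\sqrt\Lambda\,\varphi$ solves~\eqref{eq:nld} and $W(\psi)=\Lambda^2<4\pi$. By Theorem~\ref{thm:rigid} the function $|\psi|^2$ is constant, so it is a positive eigenvalue of $D$. Hence
\[
 \Lambda^2=b\,|\psi|^4\geq\frac{4\pi^2}{b},
\]
and the formula follows.

If a metric $\rho^2|dz|^2$ attains the infimum, Lemma~\ref{lem:euler} gives a solution of~\eqref{eq:nld} with $W(\psi)=\Lambda^2\le4\pi$ and $|\psi|^2$ proportional to $\rho$. By Theorem~\ref{thm:rigid} the metric is flat. The flat metrics attain the infimum exactly when $b\geq\pi$.
\end{proof}

\begin{corollary}
Every smooth periodic spinor on $T_{a,b}$ satisfies
\[
 \int\metric{D\psi}{\psi}\le\max\Bigl\{\frac1{2\sqrt\pi},\ \frac{\sqrt b}{2\pi}\Bigr\}\,\|D\psi\|_{L^{4/3}}^2 ,
\]
and the constant cannot be improved.
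\end{corollary}
\begin{proof}
The constant is $1/\Lambda(a,b)$. Apply~\eqref{eq:rayleigh} with $\rho=(|D\psi|^2+\delta)^{1/3}$ and let $\delta$ tend to zero. Conversely, if $D\psi=\lambda_1(g)\rho\psi$, then H\"older's inequality gives
\[
 \|D\psi\|_{L^{4/3}}^2\le\lambda_1(g)\Area(g)^{1/2}\int\metric{D\psi}{\psi}.
\]
Taking the infimum over $g$ shows that the constant is sharp.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item For $b\le\pi$ equality holds in the inequality $\Lambda\le2\sqrt\pi$ of~\cite{aghm}. This range includes the square and the equilateral torus. So, in contrast with Aubin's inequality for the Yamabe constant, equality does not characterize the round sphere. Likewise, the first Laplace eigenvalue has a maximizer, possibly with conical singularities, in every conformal class on the torus (\cite{petrides}), whereas here the extremal metric can fail to exist.
\item We do not determine $\Lambda$ for the three non-trivial spin structures. The unduloids show that Theorem~\ref{thm:rigid} fails for them. Lemma~\ref{lem:euler} and Proposition~\ref{prop:symmetric} still apply, however. Hence every minimizing metric is centrally symmetric and comes from a solution of the sinh-Gordon equation of spectral genus at most two.
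\end{enumerate}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{ammann} B.~Ammann, \emph{The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions}, Comm. Anal. Geom. \textbf{17} (2009), 429--479.

\bibitem{aghm} B.~Ammann, J.-F.~Grosjean, E.~Humbert and B.~Morel, \emph{A spinorial analogue of Aubin's inequality}, Math. Z. \textbf{260} (2008), 127--151.

\bibitem{ah} B.~Ammann and E.~Humbert, \emph{The first conformal Dirac eigenvalue on 2-dimensional tori}, J. Geom. Phys. \textbf{56} (2006), 623--642.

\bibitem{bar} C.~B\"ar, \emph{Lower eigenvalue estimates for Dirac operators}, Math. Ann. \textbf{293} (1992), 39--46.

\bibitem{bfpp} F.~E.~Burstall, D.~Ferus, F.~Pedit and U.~Pinkall, \emph{Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras}, Ann. of Math. \textbf{138} (1993), 173--212.

\bibitem{dvv} B.~Dioos, J.~Van der Veken and L.~Vrancken, \emph{Sequences of harmonic maps in the 3-sphere}, arXiv preprint, August 2014.

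\bibitem{flpp} D.~Ferus, K.~Leschke, F.~Pedit and U.~Pinkall, \emph{Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori}, Invent. Math. \textbf{146} (2001), 507--593.

\bibitem{friedrich} T.~Friedrich, \emph{On the spinor representation of surfaces in Euclidean 3-space}, J. Geom. Phys. \textbf{28} (1998), 143--157.

\bibitem{hitchin} N.~J.~Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{kmp} M.~Karpukhin, A.~M\'etras and I.~Polterovich, \emph{Dirac eigenvalue optimisation and harmonic maps to complex projective spaces}, arXiv:2308.07875.

\bibitem{lawson} H.~B.~Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

\bibitem{liyau} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

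\bibitem{petrides} R.~Petrides, \emph{Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. \textbf{24} (2014), 1336--1376.

\bibitem{pinkall} U.~Pinkall, \emph{Regular homotopy classes of immersed surfaces}, Topology \textbf{24} (1985), 421--434.

\bibitem{ps} U.~Pinkall and I.~Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem{schmidt} M.~U.~Schmidt, \emph{A proof of the Willmore conjecture}, arXiv:math/0203224.

\end{thebibliography}

\end{document}
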